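\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,mathrsfs,times}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newenvironment{pf}{\par\smallskip\noindent\emph{Proof.}}{\hfill$\square$\par\medskip}
\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}\def\bA{{\mathbb A}}\def\Qb{\overline{\mathbb Q}}
\def\cM{{\mathscr M}}\def\cD{{\mathscr D}}\def\cE{{\mathscr E}}\def\cN{{\mathscr N}}
\def\cO{{\mathscr O}}\def\cS{{\mathscr S}}\def\cX{{\mathscr X}}
\def\reg{{\mathrm{reg}}}\def\NS{{\mathrm{NS}}}\def\NF{{\mathrm{NF}}}
\def\Div{{\mathrm{Div}}}\def\GL{{\mathrm{GL}}}\def\SO{{\mathrm{SO}}}
\def\tor{{\mathrm{tor}}}\def\Ker{{\mathrm{Ker}}}
\def\wt#1{\widetilde{#1}}\def\ol#1{\overline{#1}}
\def\lra{\longrightarrow}\def\ot{\otimes}\def\op{\oplus}

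\begin{document}
\title{Real regulator on $K_1$ of a dense set of surfaces\\ of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
Fix the algebraic closure $\Qb\subset\C$, and consider a smooth projective surface $X$ over $\Qb$. On the weight two part of $K_1(X)$ one has Beilinson's {\it real regulator}
\[
\reg:H^3_\cM(X,\Q(2))\lra H^{1,1}_\R(X):=H^2(X(\C),\R)\cap H^{1,1}.
\]
The {\it Hodge-$\cD$-conjecture} predicts that its image spans the target (\cite{Be}). In this paper we prove the conjecture on a dense subset of a moduli space of surfaces of general type, and we prove parts of it on dense subsets of infinitely many others. Unless we say ``Zariski'', density refers to the complex topology.

\medskip

The decomposable elements span $\NS(X)\ot\R$, so the conjecture asks for the most cycles when the Picard number is smallest. Chen and Lewis proved it for general complex K3 and abelian surfaces (\cite{CL1}). Cycles with the expected regulators are also known on products of modular curves (\cite{Be}) and on Hilbert modular surfaces (\cite{R}). For other surfaces much less is known. On a very general complex surface of degree $\geq5$ in $\P^3$ every regulator lies in $\NS(X)\ot\R$ (\cite{M}, \cite{CL2}), and hence no construction can work for all complex points of the moduli space. Regulator indecomposable elements were found on special families: on certain quintics (\cite{M}, \cite{MS}), on cyclic coverings of $\P^1\times\P^1$ (\cite{NS}), and by Asakura on elliptic surfaces over $\Q$ with unbounded $p_g$ (\cite{A}). As far as we know, it was open whether quintics with such an element are Zariski dense, and the conjecture was not known for any surface of general type with Picard number $1<h^{1,1}$.

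We obtain the following.
\begin{itemize}
\item In the moduli space of minimal surfaces of general type with $K^2=1$ and $p_g=2$, the surfaces over $\Qb$ which have Picard number $1$ and satisfy the Hodge-$\cD$-conjecture are dense (Cor.~\ref{main-cor}). Here $h^{1,1}=29$.
\item For every $m\geq2$ there is a family of Horikawa surfaces with $28m$ moduli, $p_g=4m-2$ and $h^{1,1}=32m-2$. For a dense set of its members over $\Qb$, the Picard number is $2$ and the regulators span a space of dimension at least $28m+2>\frac78h^{1,1}$ (Thm.~\ref{main}).
\item Every smooth surface $X\subset\P^3$ of degree $\geq5$ is a limit of surfaces over $\Qb$ with Picard number $1$ which carry regulator indecomposable elements. The limits of the regulators span $H^{1,1}_\R(X)$ (Thm.~\ref{P3}).
\end{itemize}
We do not prove the conjecture at all algebraic points of these families. Nor do we claim that our elements are integral, or relate them to $L$-values.

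Our starting point is the class attached to a multiplicative fiber of an elliptic surface (\cite{CDKL}, \cite{A} \S4.1). A nodal curve of higher genus carries such a class if the two branches of the node differ by a torsion point. Conditions of this kind go back to \cite{M} and \cite{Co}. The formula for the regulator makes sense without the torsion condition (cf.~\cite{L}) and is continuous in the moduli. We can therefore treat non-vanishing and torsion separately. For non-vanishing we move the Hodge filtration by monodromy while keeping its conjugate fixed. For torsion we use the Betti map (\cite{ACZ}, \cite{G}), which Voisin applied to zero-cycles in \cite{V}. In the first two results the torsion conditions use up all the moduli, so one cannot deform the surface to lower its Picard number. Instead we lift suitable points from finite fields, and spread them over the moduli space by Galois conjugation.

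\medskip

In \S\ref{reg-sect} we express the regulator by potentials on curves. In \S\ref{tor-sect} we study the points where sections of abelian schemes become torsion. The Horikawa surfaces and the surfaces with $K^2=1$ are treated together in \S\ref{g2-sect}, and the surfaces in $\P^3$ in \S\ref{P3-sect}. The appendix \S\ref{app-sect} contains two monodromy computations.

\section{Real regulator and potentials}\label{reg-sect}
\subsection{The regulator integral}
Let $X$ be a smooth projective surface over $\Qb$ or $\C$. The group $H^3_\cM(X,\Q(2))$ is spanned by finite sums $\xi=\sum[f_i,D_i]$. Here $D_i\subset X$ is an irreducible curve, $f_i$ is a nonzero rational function on its normalization $\wt D_i$, and $\sum\Div(f_i)=0$ as a zero-cycle on $X$. We omit the Tate twist and a nonzero constant factor. The real regulator is then characterized by
\begin{equation}\label{reg-eq}
\reg(\xi)\cdot\eta=\sum_i\int_{D_i}\log|f_i|\,\eta
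\end{equation}
for all closed real $(1,1)$-forms $\eta$ (\cite{Be}, \cite{CL1}). A decomposable element $[c,D]$ with $c$ constant goes to $\log|c|\cdot[D]$. In particular $\xi$ is regulator indecomposable if $\reg(\xi)\notin\NS(X)\ot\R$.

\subsection{The functionals $G$}\label{G-sect}
Put $d^c=\frac{\sqrt{-1}}{2\pi}(\ol\partial-\partial)$. If $D$ is irreducible and $\eta\cdot D=0$, there is a smooth real function $u_D$ on $\wt D$ with $dd^cu_D=\eta|_{\wt D}$. It is unique up to a constant, and we call it a {\it potential}. By the Poincar\'e--Lelong formula,
\begin{equation}\label{PL}
\int_D\log|f|\,\eta=u_D(\Div(f)).
\end{equation}
We use two configurations.
\begin{itemize}
\item[(I)] $D$ is irreducible and $p,q\in\wt D$ are the branches of a node. For $\eta\cdot D=0$ put
\[G(\eta):=u_D(p)-u_D(q).\]
\item[(II)] $D_1,D_2$ are smooth irreducible curves and $p,q\in D_1\cap D_2$. For $\eta\cdot D_1=\eta\cdot D_2=0$ put
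\[G(\eta):=\bigl(u_{D_1}(p)-u_{D_1}(q)\bigr)-\bigl(u_{D_2}(p)-u_{D_2}(q)\bigr).\]
\end{itemize}
\begin{lem}\label{G-lem}
{\rm(1)} $G(\eta)$ depends only on the cohomology class of $\eta$. It is continuous in families in which the surfaces and the normalized curves vary smoothly.

{\rm(2)} Suppose that $p-q$ is torsion in the Jacobian of $\wt D$ in case {\rm(I)}, or in both Jacobians in case {\rm(II)}. Then there is $\xi\in H^3_\cM(X,\Q(2))$ such that $\reg(\xi)\cdot\eta=G(\eta)$ for all $\eta$ as above. It is defined over $\Qb$ if the configuration is.
\end{lem}
\begin{pf}
(1) An exact real $(1,1)$-form is $dd^cv$ for a function $v$ on $X$. The restrictions of $v$ are potentials, so $G(dd^cv)=0$. For continuity, choose a smooth family of K\"ahler metrics. The harmonic forms on the surfaces and the Green operators of the curves then vary smoothly.

(2) In case (I) choose $f$ with $\Div(f)=n(p-q)$ and put $\xi=\frac1n[f,D]$. In case (II) choose such a function $f_i$ on each $D_i$ and put $\xi=\frac1n([f_1,D_1]+[f_2^{-1},D_2])$. Now apply \eqref{reg-eq} and \eqref{PL}.
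\end{pf}

\section{Torsion points of sections}\label{tor-sect}
\subsection{Betti map}
Let $S$ be a smooth irreducible quasi-projective variety over $\Qb$. Let $A_i\to S$ $(i\in I)$ be finitely many principally polarized abelian schemes, of relative dimensions $g_i\geq1$, with sections $\sigma_i$. We use the following notations.
\begin{itemize}
\item $\sigma=(\sigma_i)$ is the section of $A=\prod A_i$, and $g=\sum g_i$.
\item $S_\tor$ is the set of $s\in S(\Qb)$ such that $\sigma(s)$ is torsion.
\item $\beta$ is the {\it Betti map}. It is the real analytic map to $\R^{2g}$, defined locally on $S(\C)$, which gives the coordinates of a logarithm of $\sigma$ in a basis of the period lattice.
\item For $J\subset I$, $\mu(J)$ is the dimension of the image of $S$ under the moduli map $s\mapsto(A_{i,s},\sigma_i(s))_{i\in J}$.
\end{itemize}
\begin{thm}[Gao]\label{gao}
Suppose that the geometric generic fibers of the $A_i$ are simple and pairwise non-isogenous, that no $\sigma_i$ is a torsion section, and that $\mu(J)\geq\sum_{i\in J}g_i$ for all $J\subset I$. Then $\beta$ is a submersion on a dense open subset of $S(\C)$.
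\end{thm}
This is the case $l=g$ of \cite{G} Thm.~1.1. Indeed, under our hypotheses the only abelian subschemes of $A$ are the partial products, and no multiple of $\sigma$ lies in a proper one.

The conclusion implies that {\it $S_\tor$ is dense in $S(\C)$}. The reason is that $\beta^{-1}(\Q^{2g})$ is dense, and that the algebraic points are dense in each of the $\Qb$-schemes $\{n\sigma=0\}$.

\subsection{Torsion points with minimal Picard number}
When $\dim S=g$, the points of $S_\tor$ are in general isolated. The following controls the Picard number at such points.
\begin{prop}\label{lift}
Suppose that all $g_i=1$, that $\dim S=g$, and that $\beta$ is a submersion on a dense open set. Let $\cX\to S$ be a smooth projective family of surfaces with an orthogonal decomposition $H^2(X_s,\Q)=P\op H$, where $P$ is spanned by classes of divisors on $\cX$. Suppose that $\dim H$ is even and that the Zariski closure of the monodromy group on $H$ contains $\SO(H)$. Then
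\[
S_\tor^{\min}:=\{s\in S_\tor\mid\NS(X_s)\ot\Q=P\}
\]
is dense in $S(\C)$.
\end{prop}
We are free to replace $S$ by a non-empty Zariski open set or by a connected finite \'etale cover. So we assume that $A$ has a level $3$ structure, that $S\subset\bA^r$, and that $A_i$ is given by $y^2=x^3+b_ix+c_i$, where $b_i$ and $c_i$ are among the coordinates of $\bA^r$.
\begin{lem}\label{nocurve}
After shrinking $S$, all the data have a model over a smooth scheme $\cS\subset\bA^r_R$, where $R$ is a number ring with finitely many primes inverted, such that the following holds. There is no curve in a geometric closed fiber of $\cS/R$ on which $\sigma$ is a torsion section.
\end{lem}
\begin{pf}
Let $h$ be the Weil height on projective spaces, and put $\hat h(Q)=\lim4^{-j}h(x(2^jQ))$. There is an absolute integer $C\geq1$ such that
\begin{equation}\label{zimmer}
|\hat h(Q)-h(x(Q))|\leq C(h(s)+1),\qquad s\in S(\Qb),\ Q\in A_{i,s}(\Qb).
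\end{equation}
The same estimate holds without ``$+1$'' over the function field of a curve in any characteristic $\neq2,3$, the height being the degree. Both follow from the duplication formula (\cite{Z}).

Since $\beta$ has rank $2\dim S$ somewhere, the height inequality \cite{DGH} Thm.~1.6 applies. It gives $c>0$, $c'$ and a non-empty Zariski open set $S'\subset S$ such that
\[
\sum_i\hat h(\sigma_i(s))\geq c\,h(s)-c',\qquad s\in S'(\Qb).
\]
Fix $n$ with $n^2c\geq2gC+2$, and put $h_n(s)=\sum_ih(x(n\sigma_i(s)))$. By \eqref{zimmer}, $h_n-(gC+2)h$ is bounded below on $S'(\Qb)$.

Choose a smooth projective compactification $\ol S$ on which the inclusion in $\P^r$ and the map $(x(n\sigma_i))_i$ to $(\P^1)^g$ are morphisms. Let $L$ and $L_n$ be the pull-backs of $\cO(1)$ and $\cO(1,\dots,1)$. The lower bound shows that $L_n-(gC+2)L$ has non-negative degree on every irreducible curve meeting $S'$. Hence it is pseudo-effective (\cite{BDPP} Thm.~0.2). Since $L$ is big, so is $L_n-(gC+1)L$, and some positive multiple of it has a nonzero section.

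Spread out $\ol S$, the morphisms and this section over a ring $R\ni1/6$, and choose $\cS$ so small that the section does not vanish on it. Let $s$ be the generic point of a curve in a geometric closed fiber of $\cS$. Then $h_n(s)\geq(gC+1)h(s)$ and $h(s)>0$. If $\sigma(s)$ were torsion, the function field version of \eqref{zimmer} would give $h_n(s)\leq gC\,h(s)$, a contradiction.
\end{pf}
\noindent{\it Proof of Prop.~\ref{lift}.}
Fix a prime $\ell$ invertible in $R$. The group $\pi_1(\cS)$ acts on $H\ot\Q_\ell(1)$. Let $k$ be a common multiple of the orders of the finitely many roots of unity of degree $\leq\dim H$ over $\Q_\ell$. The set of $\gamma\in\pi_1(\cS)$ with $\det(\gamma^k-1)\neq0$ is open and stable under conjugation. It is non-empty, because a general element of $\SO(H)$ has no eigenvalue of finite order when $\dim H$ is even. By the Chebotarev theorem (\cite{S1} Thm.~7), it contains the Frobenius of a closed point $z\in\cS$. Every divisor class on the geometric fiber $X_{\ol z}$ is fixed by a power of Frobenius. Hence $X_{\ol z}$ has Picard number $\dim P$.

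We lift $z$ by counting equations, as is done for rational curves in \cite{BHT}. Since the residue field of $z$ is finite, $n\sigma(z)=0$ for some $n\geq1$. The subscheme $\{n\sigma=0\}$ is locally defined by $g$ equations in $\cS$, and $\dim\cS=g+1$. Therefore any component of it through $z$ has dimension $\geq1$. By Lem.~\ref{nocurve} its closed fibers over $R$ are finite. So it is the closure of a point $s\in S_\tor$. The Picard number does not decrease under specialization, and hence $s\in S_\tor^{\min}$.

The same argument applies to every non-empty open subscheme of $\cS$. Thus $S_\tor^{\min}$ is Zariski dense. Let $K$ be the fraction field of $R$. We can choose a sequence $s_j\in S_\tor^{\min}$ which has only finitely many terms in each proper closed $K$-subvariety.

The equidistribution theorem (\cite{K} Thm.~1, \cite{YZ} Thm.~6.2.3) applies to any such sequence with $\hat h(\sigma(s_j))\to0$, provided that $\beta$ has rank $2\dim S$ somewhere. It says that the $\mathrm{Gal}(\Qb/K)$-orbits of the $s_j$ equidistribute in $S(\C)$ with respect to the normalized top power of the Betti form. In our case this measure is a positive multiple of $|d\beta_1\wedge\dots\wedge d\beta_{2g}|$. It has full support, so the union of the orbits is dense. Finally $S_\tor^{\min}$ is stable under $\mathrm{Gal}(\Qb/K)$. \hfill$\square$

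\section{Real regulator on $K_1$ of genus two fibrations}\label{g2-sect}
\subsection{Notations}\label{not-sect}
Let $m\geq1$. Put $\cE=\bigoplus_{j=2}^5\cO_{\P^1}(2mj)$, and let $\bA=H^0(\P^1,\cE)$, an affine space of dimension $28m+4$. For $a=(a_2,\dots,a_5)\in\bA$ we consider
\begin{equation}\label{W}
f:X=X_a\lra\P^1,\qquad f^{-1}(t):\ y^2=x^5+a_2(t)x^3+a_3(t)x^2+a_4(t)x+a_5(t).
\end{equation}
Here $x$ and $y$ are the fiber coordinates of $\cO(2m)$ and $\cO(5m)$, and $X$ is completed by a section $e$ at infinity. Thus $X$ is the double cover of the Hirzebruch surface ${\mathbb F}_{2m}$ branched along the negative section and the zero locus of the right hand side.
\begin{itemize}
\item $M\subset\bA$ is the open set where the discriminant of the quintic has $40m$ simple zeros $t_i\in\P^1$. For $a\in M$ the surface $X$ is smooth, and each fiber $D_i=f^{-1}(t_i)$ is irreducible with one node.
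\item The formulas for double covers give $e^2=-m$ and
\[
b_1=0,\quad K^2=8m-8,\quad p_g=4m-2,\quad h^{1,1}=32m-2.
\]
For $m\geq2$, $X$ is a minimal surface with $K^2=2p_g-4$, that is, a Horikawa surface (\cite{H}).
\item $\NF\subset H^2(X,\Q)$ is the span of $e$ and a fiber, and $H=\NF^\perp$. We have $\dim H=40m-8$, and $H^{1,1}_\R:=H_\R\cap H^{1,1}$ has dimension $32m-4$.
\item $T\to M$ is a connected component of the finite \'etale cover on which the $t_i$ and the branches $p_i,q_i\in\wt D_i$ of the nodes are labelled.
\item $A_i\to T$ is the elliptic curve $\wt D_i$ with origin on $e$, and $\sigma_i=p_i-q_i=2p_i$.
\item $G_i:H^{1,1}_\R\to\R$ is the functional of type (I) attached to $(D_i,p_i,q_i)$.
\end{itemize}
The group $\GL_2$ acts on $M$ and $T$ by substitution in the binary forms $a_j$. The action preserves the isomorphism class of the fibration.

\subsection{Moduli of the singular fibers}
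\begin{lem}\label{moduli}
For every $J\subset\{1,\dots,40m\}$ one has $\mu(J)\geq\min(\#J,28m)$. If $\#J\leq2$, then $\mu(J)=2\#J$. In particular the $A_i$ are pairwise non-isogenous and no $\sigma_i$ is a torsion section.
\end{lem}
\begin{pf}
Let $\Delta\subset\C^4$ be the discriminant of the quintics in \eqref{W}. Let $\C^\times$ act on it by scaling $x$. A smooth point of $\Delta$ is a quintic $(x-c)^2\varphi(x)$, and it gives the elliptic curve $w^2=\varphi(x)$ with the two points above $x=c$. Conversely the pair $(A_i,\sigma_i)$ determines the $\C^\times$-orbit of the quintic up to finitely many choices. Hence $\mu(J)$ is the generic rank of the map $T\to(\Delta/\C^\times)^J$.

Regard a general $a$ as a weighted homogeneous map $\C^2\to\C^4$. Its differential has rank $2$ away from the origin, since a drop in rank at a given point of $\P^1$ imposes three conditions on $a$. So it defines an exact sequence of vector bundles
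\begin{equation}\label{normal}
0\lra\cO(1)^{\op2}\lra\cE\lra\cN\lra0.
\end{equation}
Write $\cN=\cO(n_1)\op\cO(n_2)$. Then $n_1+n_2=28m-2$, and $n_1,n_2\geq4m$ because $\cN$ is a quotient of $\cE$. The map $H^0(\cE)\to H^0(\cN)$ is surjective.

Since $t_i$ is a simple zero of the discriminant, the image of the differential at $t_i$ is transversal to $\Delta$. It meets the tangent space of $\Delta$ in the tangent line to the $\C^\times$-orbit. Therefore the tangent space of $\Delta/\C^\times$ at $a(t_i)$ is the fiber $\cN_{t_i}$. The differential of our map is then the evaluation $H^0(\cE)\to\bigoplus_{i\in J}\cN_{t_i}$. Thus
\[
\mu(J)=\min(\#J,n_1+1)+\min(\#J,n_2+1),
\]
and the assertions follow.
\end{pf}
\begin{prop}\label{dense}
Let $I\subset\{1,\dots,40m\}$ have $28m$ elements. The points of $T(\Qb)$ at which all $\sigma_i$ $(i\in I)$ are torsion and $X$ has Picard number $2$ are dense in $T(\C)$.
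\end{prop}
\begin{pf}
By \eqref{normal}, a general $\GL_2$-orbit has dimension $4$. Choose a smooth irreducible locally closed $S\subset T$ over $\Qb$, of dimension $28m$, such that $\GL_2\times S\to T$ is dominant. The numbers $\mu(J)$ are the same for $S$ and $T$. By Lem.~\ref{moduli}, Thm.~\ref{gao} applies to $(A_i,\sigma_i)_{i\in I}$ on $S$.

The monodromy group of $H$ over $S$ has finite index in that over $M$. Its Zariski closure therefore contains $\SO(H)$ by Prop.~\ref{mono}~(1). By Prop.~\ref{lift}, the points in question are dense in $S(\C)$. Their translates by $\GL_2(\Qb)$ are dense in $T(\C)$.
\end{pf}

\subsection{Relative cohomology and the Hodge filtration}\label{hodge-sect}
Our next aim is to show that the $G_i$ span the dual of $H^{1,1}_\R$. Put $D=\bigcup D_i$, $U=X-D$, $B=\P^1-\{t_i\}_i$ and
\[
V:=\Ker[H^2(U,\Q)\to H^2(f^{-1}(t),\Q)]=H^1(B,R^1f_*\Q),\qquad F:=F^2V_\C,
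\]
where $t\in B$. The spaces $V$ form a variation of mixed Hodge structure on $M$. Since $H^3(X,\Q)=0$, the residue map gives an exact sequence
\[
0\lra W_2\lra V\lra\bigoplus_iH_1(D_i,\Q(-2))\lra0.
\]
Here $W_2$ is the image of the classes on $X$ which are orthogonal to a fiber. The quotient $W_3/W_2=\bigoplus H_1(\wt D_i,\Q(-2))$ has types $(2,1)$ and $(1,2)$, and $V/W_3$ has type $(2,2)$.

We also describe $V$ by cocycles $c$ of $\pi_1(B)$ with values in $H^1$ of a smooth fiber. Let $\gamma_i$ be a loop around $t_i$ and $\alpha_i$ its vanishing cycle. The residue of $c$ at $D_i$ is $c(\gamma_i)$ modulo $\Q\alpha_i$. Hence the functionals $\lambda_i(c)=\langle c(\gamma_i),\alpha_i\rangle$ give an isomorphism
\begin{equation}\label{lambda}
(\lambda_i)_i:V/W_3\overset{\cong}{\lra}\Q^{40m}.
\end{equation}
\begin{lem}\label{link}
If $F+\ol F=V_\C$, then the $G_i$ span the dual of $H^{1,1}_\R$.
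\end{lem}
\begin{pf}
Suppose $G_i(\eta)=0$ for all $i$, and let $u$ be a potential of $\eta$ on $\wt D=\coprod\wt D_i$. We compute $H^2(X,D;\C)$ by the mapping fiber of smooth forms, as in \cite{A} \S3.3. A cocycle is a triple $(\kappa,\theta,\omega)$, where $\omega$ is a closed $2$-form on $X$, $\theta$ is a $1$-form on $\wt D$ with $d\theta=\omega|_{\wt D}$, and $\kappa$ assigns a number to each node. The Hodge filtration is induced by the types of the forms.

Let $\wt\eta$ be the real class of $(0,d^cu,\eta)$. Since $u(p_i)=u(q_i)$ for all $i$, the triple $(0,du,0)$ is a coboundary. Moreover
\[
d^cu=\frac{\sqrt{-1}}{2\pi}du-\frac{\sqrt{-1}}{\pi}\partial u.
\]
So $\wt\eta$ is also represented by $(0,-\frac{\sqrt{-1}}\pi\partial u,\eta)$, and it lies in $F^1$. Under the duality $H^2(X,D)\ot H^2(U)\to\Q(-2)$ it annihilates $F$. Being real, it annihilates $\ol F$ as well, and hence all of $V$. In particular $\eta\cdot H=0$, which gives $\eta=0$.
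\end{pf}
\begin{lem}\label{move}
Suppose that the monodromy group of $V$ contains an element $1+\nu$ with $\nu(W_3)=0$ and $\nu(V)=W_2$. Then $F+\ol F=V_\C$ on a dense open subset of $M(\C)$.
\end{lem}
\begin{pf}
All spaces in this proof are complexified. We first show, at the base point, that
\begin{equation}\label{move-eq}
(1+\nu)^nF+\ol F=V\qquad\mbox{for }n\gg0.
\end{equation}
Put $Y=(F\cap W_3)+(\ol F\cap W_3)$. By the Hodge types listed above, $W_3=Y+W_2$, and there is a linear section $\epsilon:V/W_3\to F$. The left hand side of \eqref{move-eq} contains $Y$ and the image of
\[
\epsilon-\ol\epsilon+n\nu:V/W_3\lra W_3.
\]
Since $\nu$ maps onto $W_3/Y$, so does this map for $n\gg0$. Thus the left hand side contains $W_3$. It also maps onto $V/W_3$, which proves \eqref{move-eq}.

On the universal cover $\wt M$ of $M(\C)$, the space $V$ is constant and $F_s$ is holomorphic in $s$. The condition $F_s+\ol{F_{s'}}\neq V$ is given locally by equations which are holomorphic in $s$ and antiholomorphic in $s'$. It does not hold for all $(s,s')$, by \eqref{move-eq}, because $(1+\nu)^nF$ is the Hodge filtration at another point of $\wt M$. By the identity theorem it cannot hold on a non-empty open subset of the diagonal.
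\end{pf}

\subsection{The family $y^2=x^5-5x+t^N+s$}
\begin{lem}\label{nu}
An element $1+\nu$ as in Lem.~\ref{move} exists.
\end{lem}
\begin{pf}
Put $N=10m$ and $s_k=4(\sqrt{-1})^k$ for $1\leq k\leq4$. The polynomial $x^5-5x+z$ has a multiple root exactly when $z$ is one of the $s_k$. Hence for $s\neq s_1,\dots,s_4$ the surface $y^2=x^5-5x+t^N+s$ belongs to $M$. Its singular fibers lie over the four disjoint sets
\[
\Sigma_k=\{t\mid t^N=s_k-s\}.
\]
We take $s=0$ as the base point. Let $s$ move along the segment towards $s_k$, turn $N$ times around $s_k$, and come back. Denote the monodromy on $V$ by $1+\nu_k$.

We compute $\nu_k$ for $s$ near $s_k$. Fix a small disc $\Omega$ around $t=0$, and take $s$ so close to $s_k$ that $\Omega$ contains $\Sigma_k$ and no other $t_i$. Take the base point of $B$ on $\partial\Omega$. The fiber above it stays smooth at $s=s_k$, so its cohomology has no monodromy in $s$. Let $\gamma_1,\dots,\gamma_N$ be loops in $\Omega$ around the points of $\Sigma_k$, with $w=\gamma_1\cdots\gamma_N=\partial\Omega$. Over $\Omega$, the fibration is pulled back by $z=t^N+s$ from a small disc around $z=s_k$. Hence all the $\gamma_i$ have the same vanishing cycle $\alpha$, and they act by the same transvection $\tau=1+\Lambda$. Here $\Lambda v=\pm\langle v,\alpha\rangle\alpha$ and $\Lambda^2=0$.

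As $s$ turns $N$ times, $\Sigma_k$ makes one full rotation. The resulting automorphism of $\pi_1(B)$ fixes the loops outside $\Omega$ and sends $\gamma_i$ to $w\gamma_iw^{-1}$. (The opposite convention only changes the sign of $\nu_k$.) For a cocycle $c$ we have
\[
c(w\gamma_iw^{-1})=(1-\tau)c(w)+\tau^Nc(\gamma_i),\qquad\Lambda c(w)=\sum_j\Lambda c(\gamma_j).
\]
Thus $\nu_k(c)$ is the cocycle which vanishes on the loops outside $\Omega$ and has values
\begin{equation}\label{nu-eq}
\gamma_i\longmapsto\pm\Bigl(N\lambda_i(c)-\sum_{j=1}^N\lambda_j(c)\Bigr)\alpha.
\end{equation}
In particular $\nu_k(W_3)=0$ and $\nu_k(V)\subset W_2$. It follows that $\prod_k(1+\nu_k)=1+\nu$ with $\nu=\sum_k\nu_k$. Since $\nu_k$ involves only the $\lambda_i$ belonging to $\Sigma_k$, \eqref{lambda} gives $\nu(V)=\sum_k\nu_k(V)$.

We claim that $\nu_k(V)$ contains the class of every $2$-cycle lying over the interior of $\Omega$. Such a class restricts to zero outside $\Omega$ and has no residues. So it is represented by a cocycle $c$ which vanishes on the loops outside $\Omega$ and has $c(\gamma_i)=n_i\alpha$. The equation $c(w)=0$ gives $\sum n_i=0$. By \eqref{lambda}, every such $(n_i)$ occurs in \eqref{nu-eq}, and the claim follows.

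Now let $s=0$. The space $f^{-1}(\C)$ retracts to the union of $f^{-1}(0)$ and the $4N$ Lefschetz thimbles over the segments $[0,t_i]$. The $N$ thimbles $\Gamma_{k,1},\dots,\Gamma_{k,N}$ belonging to $\Sigma_k$ are permuted by $t\mapsto e^{2\pi\sqrt{-1}/N}t$. This map is the identity on $f^{-1}(0)$, so they have a common boundary. The four boundaries are the vanishing cycles of a Morsification of the singularity $y^2=x^5$, and they form a basis of $H_1(f^{-1}(0),\Q)$. Every class on $X$ orthogonal to a fiber comes from $H_2(f^{-1}(\C),\Q)$. Therefore $W_2$ is spanned by the cycles $\Gamma_{k,i}-\Gamma_{k,j}$.

When $s$ moves along $[0,s_k)$, the segments from $0$ to $\Sigma_k$ shrink into $\Omega$ without meeting any other $t_i$. By the claim, $\Gamma_{k,i}-\Gamma_{k,j}\in\nu_k(V)$. Hence $\nu(V)=W_2$.
\end{pf}

\subsection{The image of the real regulator}
\begin{thm}\label{main}
Let $m\geq1$, and let the notations be as in \S\ref{not-sect}. There is a subset of $M(\Qb)$, dense in $M(\C)$, over which $X$ has Picard number $2$ and the image of
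\[
\reg\ot\R:H^3_\cM(X,\Q(2))\ot\R\lra H^{1,1}_\R(X)
\]
has dimension at least $28m+2$. In other words, the cokernel has dimension at most $4m-4=p_g-2$. In particular the indecomposable part of $H^3_\cM(X,\Q(2))$ has rank at least $28m$.
\end{thm}
\begin{pf}
Take a non-empty open subset of $M(\C)$. By Lem.~\ref{link}, \ref{move} and \ref{nu}, there is a point of $T(\C)$ above it at which the $G_i$ span a space of dimension $32m-4\geq28m$. Choose $I$ with $28m$ elements such that the $G_i$ $(i\in I)$ are linearly independent there. By Lem.~\ref{G-lem}~(1) they remain so in a neighborhood.

By Prop.~\ref{dense}, this neighborhood contains an algebraic point, lying above the given open set, at which the $\sigma_i$ $(i\in I)$ are torsion and $\NS(X)\ot\Q=\NF$. Lem.~\ref{G-lem}~(2) gives elements $\xi_i$ $(i\in I)$ whose regulators are linearly independent modulo $\NF\ot\R$. The decomposable elements supply $\NF\ot\R$.
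\end{pf}
\begin{cor}\label{main-cor}
In the moduli space of minimal surfaces of general type with $K^2=1$ and $p_g=2$, the surfaces over $\Qb$ which have Picard number $1$ and satisfy the Hodge-$\cD$-conjecture for $K_1$ form a dense subset.
\end{cor}
\begin{pf}
The canonical model of such a surface is a hypersurface of degree $10$ in $\P(1,1,2,5)$, given by the equation \eqref{W} with $m=1$ (\cite{H}, II). Hence a general one is obtained from some $X_a$, $a\in M$, by contracting the $(-1)$-curve $e$. For $m=1$ the map in Thm.~\ref{main} is surjective. By \eqref{reg-eq} the regulator commutes with the push-forward under the contraction, and the push-forward is surjective on $H^{1,1}_\R$.
\end{pf}
\begin{rem}
{\rm Each $\xi_i$ imposes one condition, and the family has $28m$ moduli. For $m\geq2$ one should therefore not expect the remaining singular fibers to give the missing $p_g-2$ classes on a dense set.}
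\end{rem}

\section{Surfaces in $\P^3$}\label{P3-sect}
Let $X\subset\P^3_\C$ be a smooth surface of degree $d\geq5$. We use the configurations of type (II) in which $D_1\neq D_2$ are smooth plane sections and $p\neq q$. We call them {\it plane configurations}. The functional $G$ is then defined on the primitive classes in $H^{1,1}_\R(X)$.

\subsection{Non-vanishing of $G$}
\begin{lem}\label{radon}
For every primitive class $\eta\neq0$ in $H^{1,1}_\R(X)$, there is a plane configuration with $G(\eta)\neq0$.
\end{lem}
\begin{pf}
Suppose not, and fix a form representing $\eta$. Choose a point $q$ on none of the finitely many lines in $X$. For $p\in X-\{q\}$, a general plane through $p$ and $q$ cuts out a smooth curve $D$ by Bertini's theorem. Put $\Phi(p)=u_D(p)-u_D(q)$. By our assumption this does not depend on $D$. Since $D$ can locally be chosen to vary holomorphically with $p$, the function $\Phi$ is smooth on $X-\{q\}$.

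The form $dd^c\Phi-\eta$ restricts to zero on every smooth plane section through $q$. For general $p$, the line $pq$ is not tangent to $X$ at $p$. The tangent lines at $p$ of these sections then give all but finitely many lines in $T_pX$. Hence $dd^c\Phi=\eta$ at a general point, and so on all of $X-\{q\}$. Since $H^2(X,\R)\to H^2(X-\{q\},\R)$ is injective, $\eta=0$.
\end{pf}

\subsection{Approximation by torsion configurations}
Choose coordinates such that a given plane configuration is
\[
D_i=X\cap\{x_i=0\}\quad(i=1,2),\qquad p=(1:0:0:0),\quad q=(0:0:0:1).
\]
Let $S$ be the variety of forms $\phi$ of degree $d$ vanishing at $p$ and $q$ for which $X=\{\phi=0\}$, $D_1$ and $D_2$ are smooth. Let $A_i$ be the Jacobian of $D_i$ and $\sigma_i=p-q$. Thus $g_1=g_2=\binom{d-1}2$.
\begin{lem}\label{P3-dense}
The points of $S_\tor$ at which $X$ has Picard number $1$ are dense in $S(\C)$.
\end{lem}
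\begin{pf}
We check the hypotheses of Thm.~\ref{gao}. Each $(D_i,p,q)$ is a general plane curve with two general points. So $\sigma_i$ is not torsion. The geometric generic fiber of $A_i$ is simple, since the monodromy is Zariski dense in the symplectic group (\cite{D2} 4.4.1).

A smooth plane curve of degree $d\geq4$ determines its equation up to $\GL_3$. The pairs $(\phi|_{x_1=0},\phi|_{x_2=0})$ depend on $d^2+2d-1$ parameters. By the Torelli theorem, each $A_i$ has $\binom{d+2}2-9\geq g_i$ moduli, and the pair $(A_1,A_2)$ has at least $d^2+2d-19$ moduli. For $d\geq5$ the latter number exceeds both $g_1+g_2$ and $\binom{d+2}2-9$. This gives the bounds on $\mu(J)$, and it shows that $A_1$ and $A_2$ are not isogenous. Hence $S_\tor$ is dense.

Let $\phi\in S_\tor$ be defined over a number field $K\ni\sqrt{-1}$. Consider the surfaces $\phi+x_1x_2\psi=0$, where $\psi$ runs over the forms of degree $d-2$. They all contain the same curves $D_1$ and $D_2$. It remains to find $\psi$ over $K$, arbitrarily close to $0$, which gives Picard number $1$.

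By Prop.~\ref{mono}~(2), the monodromy of this family on the primitive $\ell$-adic cohomology is irreducible. For $K$-rational $\psi$ outside a thin set, the image of $\mathrm{Gal}(\Qb/K)$ contains the monodromy group (\cite{S2} \S10.6, \cite{T}). The primitive divisor classes span a subrepresentation, which is proper because $p_g>0$. So it is zero for these $\psi$. Finally, a thin set cannot contain all $K$-points of a ball. Indeed finitely many translates of the ball by projective transformations over $K$ cover the ambient projective space, whose $K$-points do not form a thin set.
\end{pf}
\begin{thm}\label{P3}
Let $X\subset\P^3_\C$ be any smooth surface of degree $d\geq5$, and let $\eta\neq0$ be a primitive class in $H^{1,1}_\R(X)$. Then there are smooth surfaces $X_n\subset\P^3$ over $\Qb$ with Picard number $1$, converging to $X$, and elements $\xi_n\in H^3_\cM(X_n,\Q(2))$ with the following property. The primitive components of $\reg(\xi_n)$ converge in $H^2(X_n,\R)\cong H^2(X,\R)$ to a class $r\in H^{1,1}_\R(X)$ with $r\cdot\eta\neq0$.

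In particular these limits span the primitive part of $H^{1,1}_\R(X)$. The surfaces over $\Qb$ which have Picard number $1$ and carry a regulator indecomposable element are dense among all surfaces of degree $d$.
\end{thm}
\begin{pf}
Choose a plane configuration with $G(\eta)\neq0$ by Lem.~\ref{radon}, and take coordinates as above. By Lem.~\ref{P3-dense}, $X$ is a limit of surfaces $X_n$ with Picard number $1$ which belong to $S_\tor$. Let $\xi_n$ be as in Lem.~\ref{G-lem}~(2). The primitive component of $\reg(\xi_n)$ is the class which represents the functional $G$ on $X_n$. By Lem.~\ref{G-lem}~(1) it converges to the class $r$ representing $G$ on $X$, and $r\cdot\eta=G(\eta)\neq0$. To return to the original coordinates, approximate the coordinate change by elements of $\GL_4(\Qb)$.
\end{pf}

\section{Appendix : Monodromy groups}\label{app-sect}
\begin{lem}\label{lefschetz}
Let $\cX$ be a smooth complex variety, flat and projective of relative dimension $2$ over an affine space. Suppose that the singular fibers are parametrized by an irreducible hypersurface, and that a general one has a single ordinary double point. For a smooth fiber $X$, let $H$ be the orthogonal complement of the image of $H^2(\cX,\Q)$ in $H^2(X,\Q)$, and suppose $H\neq0$. Then the monodromy on $H$ is absolutely irreducible. If the intersection form on $H$ is indefinite, the monodromy group is Zariski dense in $\mathrm O(H)$.
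\end{lem}
\begin{pf}
The fundamental group of the complement of the hypersurface is generated by the conjugates of one meridian. By the Picard--Lefschetz formula, the monodromy group is therefore generated by the reflections in one orbit of vanishing cycles. The invariant classes are those coming from $\cX$, and the representation is semisimple (\cite{D1} 4.1.1, 4.2.6). Hence $H$ is non-degenerate and is spanned by the vanishing cycles.

A nonzero invariant subspace of $H_\C$ is not orthogonal to all vanishing cycles. So it contains one of them, and then all of them. This proves irreducibility. By \cite{D2} 4.4.2 and 4.4.9, such a reflection group is either finite or Zariski dense in $\mathrm O(H)$. If it is finite, the invariant form is definite, since it is unique up to a scalar.
\end{pf}
\begin{prop}\label{mono}
{\rm(1)} For the family \eqref{W} over $M$, the monodromy group on $H=\NF^\perp$ is Zariski dense in $\mathrm O(H)$.

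{\rm(2)} For the family $\phi+x_1x_2\psi=0$ in the proof of Lem.~\ref{P3-dense}, the monodromy on the primitive cohomology is absolutely irreducible.
\end{prop}
\begin{pf}
(1) Let $\cX\to\bA$ be the total family. All fibers are smooth along $e$. The complement of $e$ in $\cX$ is an affine space bundle over the total space of $\cO(2m)\op\cO(5m)$. Hence $\cX$ is smooth and the image of $H^2(\cX,\Q)$ is $\NF$.

The singular points of $X_a$ correspond to those of the curve $x^5+a_2x^3+\dots+a_5=0$. In each affine chart of $\P^1$, the sections $a_2x^3+\dots+a_5$ include all polynomials of degree $\leq3$ in $(t,x)$. They therefore generate the $2$-jets at any point and the $1$-jets at any pair of points. It follows that the pairs consisting of $a$ and a singular point of $X_a$ form an irreducible variety of dimension $\dim\bA-1$. It also follows that a second singular point, or a worse singularity, occurs only in codimension $\geq2$. So Lem.~\ref{lefschetz} applies. The signature of $H$ is $(8m-4,32m-4)$, which is indefinite. Restriction to the Zariski open set $M$ does not change the monodromy group.

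(2) All fibers are smooth along $D_1\cup D_2$, because the $D_i$ are smooth Cartier divisors on them. The complement of these two divisors in the total family $\cX$ is an affine space bundle over $\P^3-\{x_1x_2=0\}\cong\C^\times\times\C^2$, and so its $H^2$ vanishes. Hence $\cX$ is smooth, and the image of $H^2(\cX,\Q)$ is spanned by $[D_1]=[D_2]$, the hyperplane class. Since $\deg\psi\geq3$, the same argument with jets shows that Lem.~\ref{lefschetz} applies.
\end{pf}

\begin{thebibliography}{CDKL}
\bibitem[A]{A} Asakura, M.: {\it Real regulator on $K_1$ of elliptic surfaces.} arXiv:1301.3625.
\bibitem[ACZ]{ACZ} Andr\'e, Y., Corvaja, P. and Zannier, U.: {\it The Betti map associated to a section of an abelian scheme.} Invent. Math. 222 (2020), 161--202.
\bibitem[Be]{Be} Beilinson, A.: {\it Higher regulators and values of $L$-functions.} J. Soviet Math. 30 (1985), 2036--2070.
\bibitem[BHT]{BHT} Bogomolov, F., Hassett, B. and Tschinkel, Y.: {\it Constructing rational curves on K3 surfaces.} Duke Math. J. 157 (2011), 535--550.
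\bibitem[BDPP]{BDPP} Boucksom, S., Demailly, J.-P., P\u aun, M. and Peternell, T.: {\it The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension.} J. Algebraic Geom. 22 (2013), 201--248.
\bibitem[CDKL]{CDKL} Chen, X., Doran, C., Kerr, M. and Lewis, J.: {\it Normal functions, Picard--Fuchs equations, and elliptic fibrations on K3 surfaces.} arXiv:1108.2223.
\bibitem[CL1]{CL1} Chen, X. and Lewis, J.: {\it The Hodge-$\cD$-conjecture for K3 and abelian surfaces.} J. Algebraic Geom. 14 (2005), 213--240.
\bibitem[CL2]{CL2} Chen, X. and Lewis, J.: {\it Noether--Lefschetz for $K_1$ of a surface, revisited.} arXiv:math/0212315.
\bibitem[Co]{Co} Collino, A.: {\it Indecomposable motivic cohomology classes on quartic surfaces and on cubic fourfolds.} In Algebraic $K$-theory and its applications (Trieste, 1997), World Scientific, 1999.
\bibitem[D1]{D1} Deligne, P.: {\it Th\'eorie de Hodge II.} Publ. Math. IH\'ES 40 (1971), 5--57.
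\bibitem[D2]{D2} Deligne, P.: {\it La conjecture de Weil II.} Publ. Math. IH\'ES 52 (1980), 137--252.
\bibitem[DGH]{DGH} Dimitrov, V., Gao, Z. and Habegger, P.: {\it Uniformity in Mordell--Lang for curves.} Ann. of Math. 194 (2021), 237--298.
\bibitem[G]{G} Gao, Z.: {\it Generic rank of Betti map and unlikely intersections.} Compos. Math. 156 (2020), 2469--2509.
\bibitem[H]{H} Horikawa, E.: {\it Algebraic surfaces of general type with small $c_1^2$.} I, Ann. of Math. 104 (1976), 357--387; II, Invent. Math. 37 (1976), 121--155.
\bibitem[K]{K} K\"uhne, L.: {\it Equidistribution in families of abelian varieties and uniformity.} arXiv:2101.10272.
\bibitem[L]{L} Lewis, J.: {\it Real regulators on Milnor complexes.} $K$-Theory 25 (2002), 277--298.
\bibitem[M]{M} M\"uller-Stach, S.: {\it Constructing indecomposable motivic cohomology classes on algebraic surfaces.} J. Algebraic Geom. 6 (1997), 513--543.
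\bibitem[MS]{MS} M\"uller-Stach, S. and Saito, S. (with A. Collino): {\it On $K_1$ and $K_2$ of algebraic surfaces.} arXiv:math/0202173.
\bibitem[NS]{NS} Nemoto, Y. and Sato, K.: {\it Construction of higher Chow cycles on cyclic coverings of $\P^1\times\P^1$.} arXiv:2509.05569; Part II, arXiv:2603.04888.
\bibitem[R]{R} Ramakrishnan, D.: {\it Arithmetic of Hilbert--Blumenthal surfaces.} CMS Conf. Proc. 7, Amer. Math. Soc., 1987, 285--370.
\bibitem[S1]{S1} Serre, J.-P.: {\it Zeta and $L$ functions.} In Arithmetical Algebraic Geometry, Harper \& Row, 1965, 82--92.
\bibitem[S2]{S2} Serre, J.-P.: {\it Lectures on the Mordell--Weil theorem.} Vieweg, 1989.
\bibitem[T]{T} Terasoma, T.: {\it Complete intersections with middle Picard number $1$ defined over $\Q$.} Math. Z. 189 (1985), 289--296.
\bibitem[V]{V} Voisin, C.: {\it Torsion points of sections of Lagrangian torus fibrations and the Chow ring of hyper-K\"ahler manifolds.} In Geometry of Moduli, Abel Symp. 14, Springer, 2018.
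\bibitem[YZ]{YZ} Yuan, X. and Zhang, S.-W.: {\it Adelic line bundles on quasi-projective varieties.} arXiv:2105.13587.
\bibitem[Z]{Z} Zimmer, H. G.: {\it On the difference of the Weil height and the N\'eron--Tate height.} Math. Z. 147 (1976), 35--51.
\end{thebibliography}
\end{document}
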